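# The fluid phase of the three-dimensional Coulomb gas: universality, Debye screening and Gaussian free field fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the canonical Coulomb gas in $\mathbb R^3$ with a general confining potential, at a small inverse temperature $\beta$ that is fixed on the microscopic scale. We prove that the local point process in the bulk converges to a universal, isometry-invariant limit, that correlations decay exponentially on the scale of the Debye length, and that linear statistics have Gaussian free field fluctuations at all mesoscopic and macroscopic scales. In every dimension $d\ge3$ we also prove the conjectured surface-order bound on the number variance at high temperature, and Poisson convergence throughout the intermediate regime $N^{-2/d}\ll\beta\ll1$.

## 1. Introduction

Let $d\ge3$ and $-\Delta|x|^{2-d}=c_d\delta_0$. The Coulomb gas is the probability measure
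$$d\mathbb P_{N,\beta}\propto\exp\Big[-\beta N^{\frac2d-1}\Big(\sum_{i<j}|x_i-x_j|^{2-d}+N\sum_iV(x_i)\Big)\Big]dx_1\cdots dx_N .$$
For fixed $\beta$, neighbouring particles interact with a strength independent of $N$. The mean-field regime is $\beta\asymp N^{-2/d}$. We assume throughout that
$$V\in C^2,\qquad V(x)\to\infty\ \ (|x|\to\infty),\qquad \int e^{-V}<\infty,\qquad \Delta V\le M,\qquad \beta N^{2/d}\ge1 .$$
The equilibrium measure $\mu_V$ has density $\Delta V/c_d$ in the interior of its support. Define the bulk and the local process by
$$\Sigma=\{z\in\operatorname{int}\operatorname{supp}\mu_V:\Delta V(z)>1/M\},\qquad \mathsf X^z_N=\sum_i\delta_{N^{1/d}(x_i-z)} .$$

### Previously known results

*Vanishing $\beta$.* Lambert [La] proved Poisson convergence in the mean-field regime. For the two-dimensional gas, Padilla-Garza, Peilen and Thoma [PPT], whose paper is our starting point, reached $N^{-1}\ll\beta\ll N^{-1/2}/\log N$. Thoma [T] showed that in $d=2$ all limit points are mixed Poisson when $\beta\to0$, and conjectured Poisson convergence in every dimension.

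*Fixed $\beta$.* Armstrong and Serfaty [AS] proved that subsequential limits of $\mathsf X_N^z$ exist. In $d=2$, Leblé [Le] proved that they are translation invariant, and Boursier and Leblé [BL] recently established a fluid phase in which the limit is unique. In $d=3$, to my knowledge, neither convergence nor translation invariance was known for any fixed $\beta$.

*Screening.* Brydges and Federbush [BF], and Imbrie [Im] for jellium, constructed exponentially clustering states at high temperature in $d=3$. They use the sine-Gordon transformation for grand-canonical systems with specially chosen boundary conditions. Their results do not cover $\mathbb P_{N,\beta}$.

*Fluctuations.* In $d=3$, smooth macroscopic linear statistics were known to fluctuate by $O(N^{1/3})$ [S1, CH]. Serfaty [S1] derived a central limit theorem at the scale $N^{1/6}$, conditionally on the absence of a phase transition and on an unproved rate in the free energy expansion. The number variance is conjectured to be of surface order [MY, JLM]. Up to logarithms, this is known for a hierarchical model [Ch, GS]. For the true gas in $d=3$, Lachièze-Rey [LR] obtained $O(R^2\log R)$ for balls, after averaging over centres and on a restricted range of scales.

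### New results

In Theorems 1–3, $d=3$ and $\beta\in(0,\beta_0]$ is fixed, where $\beta_0>0$ depends only on $M$.

**Theorem 1 (thermodynamic limit and universality).** There is a family $(\mathsf P_\Gamma)_{0<\Gamma\le\Gamma_0}$ of isometry-invariant point processes of intensity one, independent of $V$, such that for every $z\in\Sigma$,
$$\sum_i\delta_{(N\mu_V(z))^{1/3}(x_i-z)}\ \longrightarrow\ \mathsf P_\Gamma,\qquad \Gamma=\beta\mu_V(z)^{1/3},$$
in total variation on every bounded set. If $\Delta V$ is $\alpha$-Hölder near $z$, the rate is $O(N^{-\alpha/3}\log^{7/2}N)$. If $\Delta V$ is constant near $z$, the rate is $O(e^{-cN^{1/3}})$.

**Theorem 2 (Debye screening).** Let $z\in\Sigma$, $\ell_D=(\beta\Delta V(z))^{-1/2}$, $s\ge1$ and $t\ge0$. Let $F$ be a function of $\mathsf X^z_N$ inside $B_{s\ell_D}$, and $F'$ a function of $\mathsf X^z_N$ outside $B_{(s+t)\ell_D}$, with $|F|,|F'|\le1$. Then
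$$|\operatorname{Cov}(F,F')|\le Cs^3e^{-ct}$$
for large $N$ and $s+t\le c_1N^{1/3}$. Here $C,c>0$ depend only on $M$, and $c_1=c_1(V,z,\beta)>0$. The same bound holds for $\mathsf P_\Gamma$, for all $s\ge1$ and $t\ge0$, with $\ell_D=(4\pi\Gamma)^{-1/2}$.

**Theorem 3 (Gaussian free field).** Let $\varphi\in C_c^2(\mathbb R^3)$, $z\in\Sigma$ and $N^{-1/3}\ll\ell_N\le1$. Suppose that the functions $\varphi_N=(N^{1/3}\ell_N)^{-1/2}\varphi((\cdot-z)/\ell_N)$ are supported in a fixed compact subset of $\Sigma$. Then
$$\sum_i\varphi_N(x_i)-\mathbb E\sum_i\varphi_N(x_i)\ \Longrightarrow\ \mathcal N\Big(0,\frac1{4\pi\beta}\int|\nabla\varphi|^2\Big).$$

The next two theorems hold in every dimension $d\ge3$.

**Theorem 4 (hyperuniformity).** There are $c,C>0$ depending only on $d$ such that, if $\beta M^{1-2/d}\le c$, then for all $N\ge2$ and $z\in\mathbb R^d$,
$$\operatorname{Var}\mathsf X_N^z(f)\le CM\|f\|_2^2,\qquad \operatorname{Var}\mathsf X_N^z(h)\le C\beta^{-1}\|\nabla h\|_2^2\qquad(f\in L^2,\ h\in\dot H^1).$$
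In particular, for every bounded Borel set $\Omega$,
$$\operatorname{Var}\mathsf X^z_N(\Omega)\le CM\,\big|\{x:\operatorname{dist}(x,\partial\Omega)\le(\beta M)^{-1/2}\}\big| .$$

**Theorem 5 (Poisson statistics).** If $\beta_N\to0$, $\beta_NN^{2/d}\to\infty$ and $z\in\Sigma$, then $\mathsf X^z_N$ converges in law to the Poisson process of intensity $\mu_V(z)$.

The threshold $\beta_0$ is small and is not made explicit. Theorems 1–3 are proved only for $d=3$; the argument needs the Coulomb kernel to be locally square integrable.

### Method

Section 2 proves a spectral gap for heat-bath dynamics, uniformly in $N$. It uses a Bochner identity in the spirit of [BCDP]. As observed in [KKO], such an identity gives a gap when $1-e^{-\text{interaction}}$ is positive definite. That fails here, and we absorb the defect using an operator form of isotropic averaging [T]. Section 3 deduces a pointwise mean-field equation, following the route through correlation functions used in [La, PPT].

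Sections 4 and 5 are the core. Adding a divergence-free Gaussian field to the electric field makes the Coulomb energy local, as in Villain duality and in [MR]. We remove the constraint of integer charges by a random rounding, and then whiten the resulting massive Gaussian field. This represents the gas *exactly* as a finite-range perturbation of a product measure, small outside a sparse random set. Two independent gases can then be swapped on subcritical clusters, in the spirit of [vdB, Sh].

## 2. Variance bounds

Fix $z$ and $m>0$. Put $T=(\beta m)^{1/2}N^{1/d}$ and apply the map $x\mapsto T(x-z)$. In these *Debye units* the gas has law
$$P_{N,W}\propto\exp\Big(-\frac1\lambda\sum_{i<j}G(x_i-x_j)-\sum_iW(x_i)\Big),\qquad G=\frac{|x|^{2-d}}{c_d},$$
where
$$\lambda^{-1}=c_d\beta^{d/2}m^{d/2-1},\qquad W=\beta N^{2/d}V(z+\cdot/T),\qquad\Delta W=\Delta V(z+\cdot/T)/m .$$
We take $m=\Delta V(z)$, except in the proof of Theorem 4. Write $X=\sum_i\delta_{x_i}$, let $\rho_j$ be its correlation functions, and put $\rho=\rho_1$.

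Let $\kappa$ be the probability density proportional to $e^{-|x|}\mathbf 1_{|x|\ge1}$. Call $W$ *admissible* if it is bounded below, $e^{-W}\in L^1$, and
$$\kappa*W\le W+K .$$
This inequality holds if $W=W_1+W_2$ with $\Delta W_1\le K_1$ and $|W_2|\le K_1$, with $K=K(d,K_1)$. Below, $W$ is admissible, constants depend only on $d$ and $K$, and $\lambda$ is large.

For a finite configuration $Y$, put $r_Y(x)=\exp\big(-W(x)-\lambda^{-1}\sum_{y\in Y}G(x-y)\big)$.

**Lemma 2.1.** We have
$$r_Y(x)\le C\exp\Big(-\frac c\lambda\sum_{y\in Y}\kappa(x-y)\Big)\,(\kappa*r_Y)(x).\tag{2.1}$$
Consequently $r_Y\le C\int r_Y$ and $\rho\le C\min(\lambda,N)$.

*Proof.* By Newton's theorem,
$$(G-\kappa*G)(x)=\int_{|y|>|x|}(G(x)-G(y))\kappa(y)\,dy\ge c\kappa(x).$$
Hence $\kappa*\log r_Y\ge\log r_Y-K+\frac c\lambda\sum_{y\in Y}\kappa(\cdot-y)$, and Jensen's inequality gives (2.1). It follows that $r_Y\le C\int r_Y$, and so $\rho\le CN$.

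For numbers $0\le\kappa_j\le\|\kappa\|_\infty$, the bound $se^{-cs/\lambda}\le C\lambda$ gives
$$\sum_j\kappa_j\exp\Big(-\frac c\lambda\sum_{i\ne j}\kappa_i\Big)\le C\lambda.\tag{2.2}$$
By (2.1) and exchangeability, $\rho(x)$ is at most $C$ times the expectation of the left side of (2.2), with $\kappa_j=\kappa(x-x_j)$. ∎

**Proposition 2.2.** Let $N\ge2$ and $\mathcal D_iF=F-\mathbb E[F\mid x_j,\ j\ne i]$. Every symmetric $F\in L^2$ satisfies $\operatorname{Var}F\le2\sum_i\mathbb E(\mathcal D_iF)^2$. Moreover,
$$\operatorname{Var}X(f)\le C\lambda\|f\|_2^2,\qquad\operatorname{Var}X(h)\le C\lambda\|\nabla h\|_2^2\qquad(f\in L^2,\ h\in\dot H^1).\tag{2.3}$$

*Proof. Step 1: the kernel.* Let $k=1-e^{-G/\lambda}$ and $a=\lambda^{-1/(d-2)}$. Then $k(x)=k_1(x/a)$ with $k_1=1-e^{-G}$. The function $-\Delta k_1=e^{-G}|\nabla G|^2$ is a radial probability density. Its Fourier transform is continuous, bounded by $1$ in modulus, and equal to $1$ at the origin, so it is at least $\frac12-C|q|^2$. Therefore
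$$|\hat k(q)|\le\frac1{\lambda|q|^2},\qquad \hat k(q)\ge\frac1{2\lambda|q|^2}-\frac{Ca^2}\lambda .\tag{2.4}$$

*Step 2: the Bochner identity.* Write $(x,y)=(x_1,x_2)$, $Y=(x_3,\dots,x_N)$, $r=r_Y$ and $Z=\int r$. The density of the gas has the form $p(Y)r(x)r(y)(1-k(x-y))$. Set
$$[\Phi]=N(N-1)\int\Phi(Y)p(Y)\,dY .$$
Since $r\le CZ$, we have $k*r\le CZ/\lambda$. Hence $[Z^2]\le2N(N-1)$.

Let $\mathcal L=\sum_i\mathcal D_i$, let $F$ be symmetric, and put $\mathcal I=\langle F,\mathcal LF\rangle=N\mathbb E(\mathcal D_1F)^2$. Define $f(x)=\mathbb E[F\mid x,Y]-c(Y)$, with $c(Y)$ chosen so that $\int rf=0$. Then
$$F_2:=\mathcal D_1F-f(x)=\mathcal D_2F-f(y).$$
The variable $\mathcal D_1F$ is orthogonal to $f(y)$, and $\mathcal D_2F$ is orthogonal to $f(x)$. Thus $\mathbb EF_2^2=\mathbb E[\mathcal D_1F\,\mathcal D_2F]+\mathbb E[f(x)f(y)]$. With $\mathcal J=N(N-1)\mathbb EF_2^2$, and using $\int rf=0$, we obtain
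$$\|\mathcal LF\|^2=\mathcal I+\mathcal J+[\langle rf,k*(rf)\rangle].\tag{2.5}$$

*Step 3: the defect.* Apply (2.1) to one factor $r(x)$ in $\|rf\|_2^2$. Since $1-k\ge c$ on the support of $\kappa$,
$$[\|rf\|_2^2]\le CN(N-1)\,\mathbb E\Big[f(x_1)^2\,\kappa(x_1-x_2)\,e^{-\frac c\lambda\sum_{i\ge3}\kappa(x_1-x_i)}\Big].$$
Now use $f(x_1)^2\le2F_2^2+2(\mathcal D_1F)^2$. In the second term, symmetrize over $x_2,\dots,x_N$ and apply (2.2). This gives
$$[\|rf\|_2^2]\le C\mathcal J+C\lambda\mathcal I.\tag{2.6}$$
As $a$ is small, (2.4)–(2.6) yield
$$\|\mathcal LF\|^2\ge\tfrac12\mathcal I+\tfrac12\mathcal J+\tfrac1{2\lambda}[\|rf\|^2_{\dot H^{-1}}].\tag{2.7}$$
The operator $\mathcal L$ is bounded, self-adjoint and nonnegative, and its kernel consists of the constants. So (2.7) gives a spectral gap of at least $\frac12$ on symmetric functions. This is the Poincaré inequality. Together with $\rho\le C\lambda$, it gives the first bound in (2.3).

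*Step 4: the gradient bound.* By density, take $h\in C_c^\infty$. Solve $\mathcal LF=X(h)-\mathbb EX(h)$ with $F$ symmetric. Since $\mathcal D_1F=\mathcal D_2F+f(x)-f(y)$,
$$\operatorname{Var}X(h)=N\mathbb E[h(x)\mathcal D_1F]=N\mathbb E[f(x)(h(x)-h(y))].$$
Equivalently,
$$(N-1)\operatorname{Var}X(h)=\big[Z\langle rf,h\rangle-\langle rf,h\,(k*r)\rangle+\langle rf,k*(rh)\rangle\big].$$
Since $k\le C/|x|$, the Minkowski and Hardy inequalities give $\|h\,(k*r)\|_2\le CZ\|\nabla h\|_2$. Sobolev's inequality gives
$$\|rh\|_{\dot H^{-1}}\le C\|r\|_{d/2}\|\nabla h\|_2\le CZ\|\nabla h\|_2 .$$
Using (2.4), and then Cauchy–Schwarz with (2.6) and (2.7), we get
$$(N-1)\operatorname{Var}X(h)\le C\|\nabla h\|_2\big[Z(\|rf\|_{\dot H^{-1}}+\|rf\|_2)\big]\le CN\|\nabla h\|_2\big(\lambda\operatorname{Var}X(h)\big)^{1/2}.\qquad∎$$

*Proof of Theorem 4.* Take $m=M$, so that $\Delta W\le1$, and rescale (2.3). For the last assertion, write $\mathbf 1_\Omega=f+h$, where $h$ is a mollification of $\mathbf 1_\Omega$ at scale $(\beta M)^{-1/2}$. ∎

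Suppose that $f$ and $h$ are bounded and that $W-f-h$ is also admissible. Applying (2.3) to $W-t(f+h)$ and integrating twice in $t\in[0,1]$ gives
$$\log\mathbb E\,e^{X(f+h)-\mathbb EX(f+h)}\le C\lambda\big(\|f\|_2^2+\|\nabla h\|_2^2\big).\tag{2.8}$$

## 3. The mean potential and Poisson statistics

Put $\epsilon=\lambda^{-2/d}$. Define the *mean potential*
$$u=W+\lambda^{-1}G*\rho-\text{const},\qquad\text{normalized by }\lambda\int e^{-u}=N .$$

**Lemma 3.1.** For $N\ge j+2$, uniformly in space,
$$\rho_j(y_1,\dots,y_j)=e^{O_j(\epsilon)}\frac{N!}{(N-j)!\,N^j}\prod_i\lambda e^{-u(y_i)}\prod_{i<l}e^{-G(y_i-y_l)/\lambda}.$$

*Proof.* Let $\tilde G$ be $G$ truncated at its value on $|x|=\lambda^{-1/d}$. It is superharmonic, and $\|\tilde G\|_\infty=\|\nabla\tilde G\|_2^2=C\lambda\epsilon$. Put $\Phi_y=X(G(\cdot-y))/\lambda$, and define $\tilde\Phi_y\le\Phi_y$ in the same way from $\tilde G$.

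Under $P_{n,W}$, with $n\ge2$, Lemma 2.1 gives $\mathbb E_n(\Phi_y-\tilde\Phi_y)\le C\epsilon$. Jensen's inequality for the lower bound, and (2.8) applied to $\tilde\Phi$ for the upper bound, give
$$\log\mathbb E_ne^{-\sum_{i\le j}\Phi_{y_i}}=-\sum_{i\le j}\mathbb E_n\Phi_{y_i}+O_j(\epsilon).\tag{3.1}$$

By (3.1) with $j=1,2$, the density $e^{-\Phi_y}/\mathbb E_ne^{-\Phi_y}$ has variance $O(\epsilon)$. So does $\tilde\Phi_x$, by (2.3). Tilting by this density therefore changes the mean of $\tilde\Phi_x$ by $O(\epsilon)$. The tilted measure is the law of the other particles under $P_{n+1,W}$ given $x_{n+1}=y$. Averaging over $y$ shows that $\mathbb E_{n+1}\Phi_x=\mathbb E_n\Phi_x+O(\epsilon)$.

Finally, $\rho_j$ is proportional to
$$\prod_ie^{-W(y_i)}\prod_{i<l}e^{-G(y_i-y_l)/\lambda}\;\mathbb E_{N-j}e^{-\sum_i\Phi_{y_i}} .$$
This proves the formula up to a constant factor. The factor is identified by integrating, first for $j=1$, and then for general $j$ using $G*\rho/N\le C$. ∎

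In particular,
$$\Delta u=\Delta W-\rho/\lambda=\Delta W-e^{-u+O(\epsilon)},\qquad u\ge-C.\tag{3.2}$$

**Lemma 3.2.** Suppose that $|\Delta W-1|\le\epsilon_1\le\frac1{20}$ on $B_{2R}$ and that $\operatorname{osc}_{B_{2R}}u<R^2/(16d)$. Then $|u|\le C(\epsilon+\epsilon_1+e^{-cR})$ on $B_{5R/4}$.

*Proof.* On $\{u>1\}\cap B_{2R}$ we have $\Delta u\ge\frac12$. Suppose $u(x_0)>1$ for some $x_0\in B_{3R/2}$. The maximum principle for $u-|x-x_0|^2/(4d)$ on $\{u>1\}\cap B_{R/2}(x_0)$ then gives $\operatorname{osc}u\ge R^2/(16d)$, a contradiction.

Thus $-C\le u\le1$ on $B_{3R/2}$. There, (3.2) reads $\Delta u=q(x)u+O(\epsilon+\epsilon_1)$ with $q=(1-e^{-u})/u\ge\frac12$. For $y\in B_{5R/4}$, compare $\pm u$ on $B_{R/4}(y)$ with the barrier
$$C(\epsilon+\epsilon_1)+Ce^{-cR}\sum_{l=1}^d\cosh\frac{x^{(l)}-y^{(l)}}2 .\qquad∎$$

We use one standard fact [S2, Chapters 2–3]. If $\beta N^{2/d}\to\infty$, the one-particle marginal of $\mathbb P_{N,\beta}$ converges weakly to $\mu_V$, and $V+|x|^{2-d}*\mu_V$ is constant in the interior of $\operatorname{supp}\mu_V$.

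By Lemma 2.1 these marginals have uniformly bounded densities, so their Coulomb potentials converge locally uniformly. Hence, for small fixed $r_0>0$ and locally uniformly in $z\in\Sigma$,
$$\operatorname{osc}_{B_{2r_0T}}u=o(T^2).\tag{3.3}$$

*Proof of Theorem 5.* Here $\lambda\to\infty$ and $T\to\infty$. Apply Lemma 3.2 with $R=r_0T$, and then let $r_0\to0$. This shows that $u\to0$ uniformly on $B_1$. By Lemma 3.1, each correlation function of $\mathsf X_N^z$ is locally uniformly bounded and converges off the diagonals to $\mu_V(z)^j$. The method of moments concludes the proof. ∎

## 4. An exact local representation

From now on $d=3$, and $W$ is admissible and continuous, with $\Delta W\le K$ in the sense of distributions and $K\ge2$. Call $(N,W)$ *$R$-regular* if
$$|\Delta W-1|\le1/\lambda\ \text{ on }B_{2R},\qquad\operatorname{osc}_{B_{2R}}u\le R .$$

**Proposition 4.1.** There are $\lambda_0,C,c>0$, depending only on $K$, with the following property. Let $\lambda\ge\lambda_0$, $R\ge C\log\lambda$ and $1\le s\le R$. Let $(N,W)$ and $(N',W')$ be $R$-regular, with $\Delta W=\Delta W'$ on $B_R$. Then:

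1. The laws of $X|_{B_s}$ and $X'|_{B_s}$ differ by at most $Cs^3e^{-c(R-s)}$ in total variation.
2. $\int_{B_1}|\nabla u-\nabla u'|\le Ce^{-cR}$.
3. Let $s+t\le R$, let $F$ depend on $X|_{B_s}$ and $F'$ on $X|_{B_{s+t}^c}$, with $|F|,|F'|\le1$. Then $|\operatorname{Cov}(F,F')|\le Cs^3e^{-ct}$.

The proof occupies Sections 4 and 5. We choose a large integer $L=L(K)$, put $\delta=L^{-20}$, and then take $\lambda$ large in terms of $L$. Until the swap at the end of Section 5, the constants $C,c$ do not depend on $L$. The symbol $o(1)$ refers to $\lambda\to\infty$ at fixed $L$, uniformly in everything else.

### 4.1 The background and the torus

Let $\chi$ be a smooth cutoff, equal to $1$ on $B_R$ and supported in $B_{R+1}$. By Lemma 3.2, (3.2) and the interior gradient estimate,
$$|\nabla(\chi u)|+|\Delta(\chi u)|\le C\lambda^{-2/3}.\tag{4.1}$$
Set
$$\mu=\rho+\lambda\Delta(\chi u),\qquad\sigma=\lambda^{-1/2}(X-\mu),\qquad\zeta=(1-\chi)u .$$
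Then $\mu$ has mass $N$. On $B_R$ we have $\mu=\lambda\Delta W$ and $\zeta=0$. The density of the gas is proportional to
$$\exp\big(-\tfrac12\langle\sigma,G\sigma\rangle_{\ne}-X(\zeta)\big).\tag{4.2}$$
Here kernels act by convolution, and the subscript $\ne$ removes the self-interactions of the point charges.

To handle Gaussian densities we pass to a torus $\mathbb T$ of side $\ell\in L\mathbb N$. Restrict the particles to a large ball $B_{R_1}$. Move the mass of $\mu$ outside $B_{\ell/4}$ uniformly into $B_{R+2}\setminus B_{R+1}$. In (4.2), replace $G$ by the mean-zero periodic Green function $G_{\mathbb T}$.

On $B_{\ell/2}$ we have $G_{\mathbb T}-G=O(1/\ell)$. So, taking first $R_1$ and then $\ell$ large, the new law is at most $2P_{N,W}$ and is arbitrarily close to $P_{N,W}$ in total variation. We work with the new laws, using the same torus for both gases. All bounds will be uniform in $R_1$ and $\ell$.

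Partition $\mathbb T$ into cubic *cells* $a$ of side $\delta$, grouped into cubic *blocks* $b$ of side $L$. Let $b^*$ and $b^{**}$ be the unions of the $3^3$ and $5^3$ blocks centred at $b$. Call $b$ *inner* if $b^{**}\subset B_R$. For a function or measure, a subscript $b$ denotes restriction to $b$.

**Lemma 4.2.** Let $f$ be a function and $F$ a vector field on $\mathbb T$, with $\|f\|_\infty+\sup_b\|F_b\|_2\le\lambda^{1/4}$. Then
$$\log\mathbb E\,e^{\langle\sigma,f\rangle+\langle\nabla G_{\mathbb T}\nu\sigma,F\rangle}\le C\big(1+\|f\|_1+\|f\|_2^2+\|F\|_1+\|F\|_2^2\big).$$
Here and below, $\nu$ is a fixed smooth radial probability density supported in $B_{1/2}$.

*Proof.* The exponent is $\langle\sigma,f+h\rangle$ with $h=-G_{\mathbb T}\nu\operatorname{div}F$. We have
$$\|h\|_\infty+\|\nabla h\|_2\le C\|F\|_2,\qquad \ell^{-2}\|h\|_\infty+\ell^{-1}\|\nabla h\|_\infty+\|\Delta h\|_\infty\le C\lambda^{1/4}.$$
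Multiply $f$ and $h$ by a cutoff that equals $1$ on $B_{\ell/4}$ and is supported in $B_{\ell/2}$. By Poincaré's inequality on $\mathbb T$, the bounds on $\|\nabla h\|_2$ and $\|\Delta h\|_\infty$ persist. So (2.8) applies to $\lambda^{-1/2}(f+h)$ under $P_{N,W}$.

For the original background, $\mathbb E\sigma=-\sqrt\lambda\,\Delta(\chi u)$. By (4.1), the mean contributes $O(\|f\|_1+\|F\|_1)$. Moving the tail of $\mu$ contributes at most $1+\|F\|_2$, and changing the law contributes at most $\log2$. ∎

### 4.2 Local operators

Let $\pi_a$ be the uniform probability density on the cell $a$. Write $\mathsf Pf=\bar f$ for cell averaging, and $f^\perp=f-\bar f$. Let $\Pi$ be the orthogonal projection of vector fields onto gradients, and $\Pi_0=1-\Pi$.

The kernel $G_0=G-\nu*\nu*G$ is nonnegative, positive definite and supported in $B_1$. Since $\hat G_0\le C/(1+|q|^2)$ and $d=3$,
$$\|G_0(\cdot-x)-G_0(\cdot-y)\|_2^2\le C|x-y|.\tag{4.3}$$

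The vector field $j_{x,y}=(x-y)\int_0^1\nu(\cdot-x-s(y-x))\,ds$ satisfies $j_{x,y}=-j_{y,x}$ and $\operatorname{div}j_{x,y}=\nu*(\delta_y-\delta_x)$. Define a linear operator $\mathsf B$ by $\mathsf B\delta_y=\int j_{x,y}\,\pi_a(x)\,dx$ for $y\in a$. Then
$$\operatorname{div}\mathsf Bf=\nu*f^\perp,\qquad\mathsf B\bar f=0 .$$
The kernel of $\mathsf B$ has range at most $1$. It is $O(\delta)$, together with each derivative in the output variable.

Choose a radial $\psi_0\in C_c^\infty$ with $\psi_0(0)=1$ and $\hat\psi_0\ge0$, and put $\psi=\psi_0/(2\pi^2|x|^2)$. By Newton's theorem in Fourier space,
$$\hat\psi(q)=(2\pi)^{-3}\int\frac{\hat\psi_0(q')}{\max(|q|,|q'|)}\,dq' .$$
Thus $\hat\psi>0$, and $|q|\hat\psi(q)-1$ decays rapidly. Dilate $\psi_0$ so that $\hat\psi(0)=1$. On $L^2(\mathbb T;\mathbb R^3)$ define the bounded operators
$$\mathsf Dw=\operatorname{div}(\psi*w),\qquad\mathsf E_1=\Pi_0+\nu\psi\Pi,\qquad\mathsf E=\mathsf E_1-\mathsf{BD},$$
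$$\mathsf A=\mathsf E^*\mathsf E+\mathsf D^*(1+\mathsf PG_0\mathsf P)\mathsf D .$$

A compactly supported radial measure of mass zero has a compactly supported Coulomb potential. Hence $\mathsf E_1=1+(\nu\psi-1)\Pi$ has range $O(1)$, and so do $\mathsf D$, $\mathsf E$ and $\mathsf A$. In Fourier space,
$$\mathsf E_1^*\mathsf E_1+\mathsf D^*\mathsf D=\Pi_0+\hat\psi^2(\hat\nu^2+|q|^2)\,\Pi .$$
This operator is bounded above and below by positive constants. It differs from $1$ by convolution with a smooth, compactly supported kernel. The remaining terms of $\mathsf A$ contain either $\mathsf B$, which is small and smoothing, or $\mathsf P$, which has rank $L^3\delta^{-3}$ on a block. Therefore
$$c\le\mathsf A\le C,\qquad\|\mathbf 1_b(\mathsf A-1)\|_{\rm tr}\le CL^3\delta^{-3}.$$

Let $\mathfrak p$ be the Taylor polynomial of $x^{-1/2}$ of degree $\lfloor c'L\rfloor$ at the midpoint of $[c,C]\ni1$, shifted by a constant so that $\mathfrak p(1)=1$. On that interval, $|x\mathfrak p(x)^2-1|\le Ce^{-cL}|x-1|$. Set
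$$\mathsf S=\mathfrak p(\mathsf A),\qquad\mathsf R=\mathsf{SAS}-1 .$$
For small $c'$, both operators have range at most $L/4$. The operator $\mathsf S$ is bounded and invertible, and
$$\|\mathsf R\|+\|\mathbf 1_b\mathsf R\|_{\rm tr}\le Ce^{-cL}.\tag{4.4}$$

### 4.3 New coordinates

Join adjacent cells by oriented edges $e=(e^-,e^+)$. For a function on edges, $\operatorname{div}$ denotes outflow minus inflow. Put $j_e=\iint j_{x,y}\,\pi_{e^-}(x)\pi_{e^+}(y)\,dx\,dy$. Given $X$, with $n_a$ points in cell $a$, we add randomness in four steps.

1. List the points of $a$ in random order. Continue the list with independent uniform points of $a$, and call the infinite list $U_a$.

2. Take independent uniform variables $\tau_e\in[0,1)$ and a scalar white noise $\xi'$. Put
$$\eta=\bar\sigma+\lambda^{-1/2}\sum_a\operatorname{div}\tau(a)\,\pi_a+\xi'^\perp,\qquad Q=\mathsf B\sigma+\lambda^{-1/2}\sum_e\tau_ej_e .$$
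Then $\operatorname{div}Q=\nu*(\sigma-\bar\eta)$.

3. Take a vector white noise $\xi$. Define $w$ by $\mathsf Dw=\eta$ and $\Pi_0w=\Pi_0(\xi+\mathsf B\eta-Q)$, and put $v=\mathsf S^{-1}w$. Since $\operatorname{div}\mathsf Ew=\nu*\bar\eta$,
$$\mathcal E:=\mathsf Ew+Q=-\nabla G_{\mathbb T}\nu\sigma+\Pi_0\xi.\tag{4.5}$$

4. Let $J_e$ be $\sqrt\lambda$ times the flux of $\psi*w$ through the face from $e^-$ to $e^+$. This is the pairing of $w$ with a compactly supported $L^2$ field, and $\operatorname{div}J(a)=\sqrt\lambda\,\eta(a)$. Fix a deterministic $J^0$ with $\operatorname{div}J^0(a)\equiv\mu(a)\pmod1$. Then $J+J^0-\tau$ is a cycle modulo $1$. The cycle group is generated by the plaquettes and three straight non-contractible loops, which we place far from $B_R$. Assign coefficients $\theta\in\mathbb R/\mathbb Z$ to these generators, uniformly among those whose associated cycle $\partial\theta$ equals $J+J^0-\tau$ modulo $1$.

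The difference $\mu-\mu'$ has integer mass and vanishes on $B_R$, and the cells not contained in $B_R$ form a connected graph. We may therefore choose the same $J^0$ for both gases on all edges touching a cell contained in $B_R$.

Assign each edge and each generator to a block that it meets. Let $\omega_b$ consist of $v_b$ together with the variables $\theta$ and $U_a$ belonging to $b$. All other variables are recovered locally from $\omega=(\omega_b)$:
$$w=\mathsf Sv,\qquad\eta=\mathsf Dw,\qquad\tau=\{J+J^0-\partial\theta\},\qquad n_a=\mu(a)+\operatorname{div}(J-\tau)(a).$$
Here $\{\cdot\}$ is the fractional part, and $X|_a$ consists of the first $n_a$ entries of $U_a$. For *arbitrary* $\omega$, these formulas produce integers $n_a$ with sum $N$.

Put $n_0=\lambda\delta^3$ and $g_0=\langle\pi_a,G_0\pi_a\rangle$. Define
$$\mathfrak s(n)=\log\frac{n!\,e^{n_0}}{n_0^n\sqrt{2\pi n_0}}+\frac{g_0n}{2\lambda}\quad(n\ge0),\qquad\mathfrak s(n)=+\infty\quad(n<0).$$
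Let $Q^b=\mathsf B\sigma_b+\lambda^{-1/2}\sum_{e\in b}\tau_ej_e$, and set
$$H_b=\tfrac12\langle v_b,\mathsf Rv\rangle+\langle\mathsf Ew+\tfrac12Q,Q^b\rangle+\tfrac12\langle\sigma_b,G_0\sigma\rangle_{\ne}-\tfrac12\langle\bar\eta_b,(1+G_0)\bar\eta\rangle+\sum_{a\subset b}\mathfrak s(n_a).\tag{4.6}$$
For non-inner $b$, also include in $H_b$ the term $X_b(\zeta)$ and the constraint that $X_b$ lies in $B_{R_1}$. Set $H_b=+\infty$ whenever a count on which it depends is negative.

For inner $b$, the function $H_b$ depends only on $\omega|_{b^*}$ and is **the same function for both gases**. For non-inner $b$, it does not depend on the blocks inside $B_{R-CL}$.

**Lemma 4.3.** Let $\mathbf P_0$ be the product measure under which $v$ is white noise, $\theta$ is uniform, and the lists have independent uniform entries. The law of $\omega$ is proportional to $e^{-\sum_bH_b}\,\mathbf P_0$.

*Proof.* Relative to counting measure and uniform lists, $(n,U)$ has density proportional to (4.2) divided by $\prod_an_a!$. Also
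$$\langle\sigma,G_{\mathbb T}\sigma\rangle_{\ne}=\langle\sigma,G_0\sigma\rangle_{\ne}+\|\Pi\mathcal E\|^2+\text{const}.$$

Modulo $1$, the divergence is a surjective homomorphism onto the cell functions of sum zero. Hence counting measure on $\{\sum n_a=N\}$, times the uniform law of $\tau$, becomes a multiple of the following measure: Lebesgue measure on mean-zero $\bar\eta$, times the uniform law of $\tau$ on the coset
$$\{\tau:\ \operatorname{div}\tau(a)\equiv\sqrt\lambda\,\eta(a)+\mu(a)\text{ for all }a\}.\tag{4.7}$$

Lebesgue measure on $\bar\eta$, times the law of $\xi'^\perp$, is proportional to $e^{\|\bar\eta\|^2/2}$ times mean-zero white noise. If $\eta$ is such a white noise, then $\Pi w$ is Gaussian with inverse covariance $\mathsf D^*\mathsf D$, and $\mathsf D^*\mathsf D-\Pi$ is trace class.

Given the variables of steps 1 and 2, $\Pi_0w$ is a white noise shifted by $-\Pi_0Z$, where $Z=Q-\mathsf B\eta$ is smooth. By the Cameron–Martin formula, these Gaussian factors and $\frac12\|\Pi\mathcal E\|^2$ contribute the following negative log-density relative to white noise for $w$:
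$$\begin{aligned}&\tfrac12\langle w,(\mathsf D^*\mathsf D-\Pi)w\rangle+\langle\Pi_0w,Z\rangle+\tfrac12\|\Pi_0Z\|^2+\tfrac12\|\nu\psi\Pi w+\Pi Z\|^2\\&\qquad=\tfrac12\langle w,(\mathsf A-1)w\rangle-\tfrac12\langle\bar\eta,G_0\bar\eta\rangle+\langle\mathsf Ew+\tfrac12Q,Q\rangle .\end{aligned}$$

For fixed $w$, taking $\tau$ uniform on (4.7) and then $\theta$ uniform on its fibre makes $\theta$ uniform. Next, $\mathsf S^{-1}$ maps the Gaussian measure of covariance $\mathsf A^{-1}$ to that of covariance $(1+\mathsf R)^{-1}$. This replaces $\langle w,(\mathsf A-1)w\rangle$ by $\langle v,\mathsf Rv\rangle$. Finally, $\sum_a(\mathfrak s(n_a)-\log n_a!)$ is constant, because $\sum_an_a=N$. ∎

## 5. Swapping two gases

Let $\omega$ and $\omega'$ be independent samples from the two systems. A *hybrid* is a configuration $\tilde\omega$ with $\tilde\omega_b\in\{\omega_b,\omega_b'\}$ for every $b$. We show that, outside a sparse set of blocks, $H_b$ is small on all hybrids.

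### 5.1 Large fields are sparse

Factor each nonzero operator $\mathbf 1_b\mathsf R\mathbf 1_{b'}$ as $\mathsf T_1^*\mathsf T_2$, with both Hilbert–Schmidt norms at most $Ce^{-cL}$. This is possible by (4.4). Consider the following bounded number of operators acting on the block $b$. The bounds in the last three rows follow from (4.3) and the kernel bound for $\mathsf B$.

| Operator $\mathsf T$ | Applied to | Bound $h_{\mathsf T}$ on the Hilbert–Schmidt norm |
|---|---|---|
| the factors of $\mathsf R$ | $v_b$ | $Ce^{-cL}$ |
| $(1-\Delta)^{-1}\mathsf{ES}$ | $v_b$ | $CL^{3/2}$ |
| $\mathsf{PDS}$ | $v_b$ | $CL^{3/2}\delta^{-3/2}$ |
| $(1-\mathsf P)G_0\mathbf 1_{b'}\mathsf{PDS}$, for $b'\subset b^*$ | $v_b$ | $CL^{3/2}\delta^{1/2}$ |
| $G_0(1-\mathsf P)$ | $\sigma_b$ | $CL^{3/2}\delta^{1/2}$ |
| $\mathsf B$ | $\sigma_b$ | $CL^{3/2}\delta^{1/2}$ |

Call $b$ *$v$-tame* if $\|\mathsf Tv_b\|_2\le L^2h_{\mathsf T}$ for the operators in the first four rows. Call it *$\sigma$-tame* if $\|\mathsf T\sigma_b\|_2\le L^2h_{\mathsf T}$ for those in the last two. In the last three rows, $L^2h_{\mathsf T}\le L^{-6}$.

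**Lemma 5.1.** Let $S$ be a set of blocks, and choose one of these conditions for each $b\in S$, all concerning $v$ or all concerning $\sigma$. The probability that all the chosen conditions fail is at most $e^{-cL^2|S|}$.

*Proof.* Let $f$ be supported on $S$ with $\|f_b\|_2\le2$, and put $y=\mathsf S(1+\mathsf R)^{-1}f$. Since $v=(1+\mathsf R)^{-1}\mathsf{SA}w$,
$$\langle v,f\rangle=\langle\mathsf Ew,F\rangle+\langle\eta,g\rangle,\qquad F=\mathsf Ey,\quad g=(1+\mathsf PG_0\mathsf P)\mathsf Dy .$$
Put $t_b=\|F_b\|_2+\|g_b\|_2$. Finite range, (4.4) and the Neumann series give $\sup_bt_b\le C$ and $\sum_bt_b\le C|S|$.

Substitute (4.5) and the definition of $\eta$. The terms in $\xi$ and $\xi'$ are Gaussian, independent of $X$, with variance at most $C|S|$. The terms in $\tau$ are bounded by $\|F\|_1+\|g\|_1\le CL^{3/2}|S|$. Lemma 4.2 applies to the terms in $\sigma$, because $\|\bar g-\mathsf B^*F\|_\infty\le C\delta^{-3/2}$. Hence
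$$\log\mathbb Ee^{\langle v,f\rangle}\le CL^{3/2}|S|.\tag{5.1}$$

Now let $\mathsf T_b$ be the chosen operator divided by $h_{\mathsf T}$. Take independent white noises $\gamma_b$ and put $f_b=\mathsf T_b^*\gamma_b$. The event $A_b=\{\|f_b\|_2\le2\}$ has probability at least $\frac34$. Given $v$, the variable $\langle v,f_b\rangle$ is Gaussian with variance $\|\mathsf T_bv_b\|^2$, so
$$c\|\mathsf T_bv_b\|\le\mathbb E_\gamma\big[|\langle v,f_b\rangle|\mathbf 1_{A_b}\big].$$
Jensen's inequality, the bound $e^{|x|}\le e^x+e^{-x}$ and (5.1) give
$$\mathbb E\exp\Big(c\sum_{b\in S}\|\mathsf T_bv_b\|\Big)\le e^{CL^{3/2}|S|}.$$
Markov's inequality proves the claim for $v$.

For $\sigma$, argue in the same way, with Lemma 4.2 in place of (5.1). Here we add to $A_b$ the condition $\|f_b\|_\infty\le\lambda^{1/4}$. The law of $f_b$ does not depend on $\lambda$, and $f_b$ is almost surely bounded by (4.3) and Kolmogorov's criterion. So $A_b$ still has probability at least $\frac12$. ∎

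### 5.2 Positions inside the cells

For inner $b$, let $\mathcal T_b$ be the event that, in both systems, all blocks of $b^{**}$ are $v$-tame and all blocks of $b^{**}\setminus b^*$ are $\sigma$-tame.

**Lemma 5.2.** Condition on all coordinates of $\omega$ and $\omega'$ except the lists in $b^*$. This determines $\mathcal T_b$. On $\mathcal T_b$, the conditional probability that $|H_b(\tilde\omega)|>1/L$ for some hybrid is at most $C/L$.

*Proof.* In every cell used below, $v$-tameness gives $\bar\eta=O_L(1)$. Hence
$$n_a=n_0+\sqrt\lambda\,\eta(a)+O(1)\in[n_0/2,\,2n_0].$$
For a particle $x_i$ in the cell $a_i$, put $d_i=\delta_{x_i}-\pi_{a_i}$, and let $\varsigma=\lambda^{-1/2}\sum_id_i$. Since $|\mu-\lambda|\le1$ on $B_R$,
$$\sigma=\varsigma+\bar\eta+o(1),\qquad\sigma^\perp=\varsigma+o(1),$$
with errors in the supremum norm. With $g=\sum_a\mathbf 1_aG_0\pi_a=O_L(1)$,
$$\langle\varsigma_b,G_0\varsigma\rangle_{\ne}=\frac1\lambda\sum_{x_i\in b}\sum_{j\ne i}\langle d_i,G_0d_j\rangle-\frac{g_0}\lambda\sum_{a\subset b}n_a-\frac2{\sqrt\lambda}\langle\varsigma_b,g\rangle.\tag{5.2}$$

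Let $\mathbb E_0$ denote expectation over independent uniform lists in $b^*$. Then the $d_i$ are independent and centred. For deterministic $h$ supported on the cells concerned,
$$\mathbb E_0\langle\varsigma,h\rangle^2\le2\|h^\perp\|_2^2,\qquad\|G_0d_i\|_2^2\le C\delta,\qquad\|\mathsf Bd_i\|_{H^2}\le C\delta.\tag{5.3}$$

*Step 1: uniform lists.* Fix one of the $2^{27}$ hybrids on $b^*$. We bound the terms of (4.6) in $L^1(\mathbb E_0)$, using tameness and (5.3).

- The term in $\mathsf R$ is $O(L^4e^{-cL})$.
- The term in $Q^b$ is $O(L^5\delta)+o(1)$. Indeed, the relevant part of $\mathsf Ew$ has $H^{-2}$ norm $O(L^{7/2})$. The field $Q^b$ and the relevant part of $Q$ have root mean square $H^2$ norm $O(L^{3/2}\delta)+o(1)$.
- The double sum in (5.2) has orthogonal terms for distinct unordered pairs. Its second moment is $O(L^3\delta)$. The last term of (5.2) is $o(1)$.
- The cross terms $\langle\varsigma_b,G_0\bar\eta\rangle$ and $\langle\varsigma,G_0\bar\eta_b\rangle$ are $O(L^{-6})$.
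- The terms $\langle\bar\eta_b,G_0\bar\eta\rangle$ cancel. The remaining terms cancel up to $o(1)$, because Stirling's formula gives
$$\mathfrak s(n_a)-\frac{g_0n_a}{2\lambda}=\tfrac12\|\bar\eta\|^2_{L^2(a)}+o(1).$$

Thus $\mathbb E_0|H_b(\tilde\omega)|\le CL^{-6}$. Under uniform lists, the event in the lemma has probability at most $CL^{-5}$.

*Step 2: the true law.* By Cauchy–Schwarz, it suffices to show that in each system the conditional density of the lists has bounded second moment under $\mathbb E_0$.

Enumerate the particles in $b^*$, and write $\varsigma=\varsigma_{\rm in}+\varsigma_{\rm out}$ for the parts inside and outside $b^*$. By Lemma 4.3 and (5.2), the density is proportional to
$$\exp\Big(-\sum_i\Delta_i-\tfrac12\|\mathsf B\varsigma_{\rm in}\|^2\Big),\qquad\Delta_i=\lambda^{-1/2}\langle d_i,h+M_i\rangle,$$
where
$$M_i=\lambda^{-1/2}\sum_{j<i}G_0d_j,\qquad h=G_0(\sigma-\varsigma_{\rm in})+\mathsf B^*(\mathsf Ew+Q-\mathsf B\varsigma_{\rm in})-\lambda^{-1/2}g .$$
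The function $h$ is fixed by the conditioning. On $\mathcal T_b$ it satisfies $\|h^\perp\|_{L^2(b^*)}\le1$, and $h=G_0\varsigma_{\rm out}+O_L(1)$ on $b^*$. By Jensen's inequality, the normalizing constant is at least $e^{-CL^3\delta^2}$. It remains to bound $\mathbb E_0e^{-2\sum_i\Delta_i}$.

Since $G_0\ge0$ and $n_a\le2n_0$, for any set of particles $j\ne i$ we have
$$\frac1\lambda\sum_j\langle d_i,G_0d_j\rangle\ge-\frac1\lambda\sum_j\big(G_0\pi_{a_j}(x_i)+G_0\pi_{a_i}(x_j)\big)\ge-\frac C\lambda\sum_{j:\,|x_j-x_i|\le2}\frac1{|x_i-x_j|+\delta}\ge-C .$$
So the $\Delta_i$ are martingale differences bounded below by $-C$. Let $\mathcal V$ be the sum of their conditional variances. Since $e^{-4x}\le1-4x+C'x^2$ for $x\ge-C$, we have $\mathbb E_0e^{-4\sum_i\Delta_i-C'\mathcal V}\le1$. Consequently
$$\mathbb E_0e^{-2\sum_i\Delta_i}\le\big(\mathbb E_0e^{C'\mathcal V}\big)^{1/2},\qquad\mathcal V\le4+\frac2{n_0}\sum_i\|M_i\|^2_{L^2(a_i)}=4+2\Big\|\sum_jY_j\Big\|^2 .$$
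Here
$$Y_j=(\lambda n_0)^{-1/2}\big(\mathbf 1_{i>j}\,G_0d_j|_{a_i}\big)_i\in\bigoplus_iL^2(a_i).$$
The vectors $Y_j$ are independent and centred. There are at most $C\lambda L^3$ of them, and $\|Y_j\|^2\le C\delta/\lambda$ by (5.3). By the bounded differences inequality, $\|\sum_jY_j\|$ is sub-Gaussian at scale $O(L^{3/2}\delta^{1/2})$. This scale is small, so $\mathbb E_0e^{C'\mathcal V}\le C$. ∎

### 5.3 Proof of Proposition 4.1

For inner $b$, put $\mathcal W_b=e^{-H_b(\omega)-H_b(\omega')}$. Let $m_b$ be the minimum of this weight over all ways of exchanging blocks between $\omega$ and $\omega'$. Given $(\omega,\omega')$, independently declare each inner block *closed* with probability $m_b/\mathcal W_b$, and *open* otherwise. In the joint law, a closed block carries the weight $m_b$ and an open block carries the weight $\mathcal W_b-m_b$.

*Open blocks are sparse.* Let $S$ be a set of inner blocks. Choose $S'\subset S$ with $|S'|\ge|S|/64$, whose elements are at mutual sup-distance at least $4$ in the block lattice. An open block $b$ has one of a bounded number of causes:

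- (a) a specified block of $b^{**}$ violates a specified tameness condition in a specified system;
- (b) $\mathcal T_b$ holds, but some hybrid has $|H_b|>1/L$;
- (c) all hybrids have $|H_b|\le1/L$, and $b$ is nevertheless declared open.

A given cause occurs at $n$ prescribed blocks of $S'$ with probability at most $(C/L)^n$. For (a), this is Lemma 5.1. For (b), apply Lemma 5.2 successively; the event at $b$ involves no lists outside $b^{**}$. For (c), use $m_b/\mathcal W_b\ge e^{-4/L}$.

If all blocks of $S'$ are open, a fixed fraction of them share a cause. A union bound therefore gives
$$\mathbb P(\text{all blocks of }S\text{ are open})\le(CL^{-c})^{|S|}.\tag{5.4}$$
Fix $L$ so large that $CL^{-c}<10^{-3}$. From now on, constants may depend on $L$.

*The swap.* Let $\mathcal K$ be the set of blocks within distance $2L$ of $B_s$. Let $\mathcal C$ be the smallest set of blocks containing $\mathcal K$ such that, for every open $b$, the set $b^*$ is either contained in $\mathcal C$ or disjoint from it. If $\mathcal C$ extends far from $\mathcal K$, there is a long self-avoiding path of open blocks, with steps of sup-length at most $2$, starting next to $\mathcal K$. By (5.4),
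$$\mathbb P\big(\mathcal C\not\subset B_{s+t-CL}\big)\le Cs^3e^{-ct}.\tag{5.5}$$

Let $s+t\le R$. On the event $\{\mathcal C\subset B_{s+t-CL}\}$, exchange $\omega$ and $\omega'$ on $\mathcal C$, and keep the labels open and closed. The set $\mathcal C$ depends only on the labels, so this map is an involution. It preserves:

- the reference measure $\mathbf P_0\otimes\mathbf P_0$;
- each closed weight $m_b$, which is invariant under all exchanges;
- each open weight, since either all or none of $b^*$ is exchanged;
- the weights of non-inner blocks, which do not involve $\mathcal C$.

Hence the map preserves the joint law. It exchanges $(X,\mathcal E)$ and $(X',\mathcal E')$ on $B_s$, and leaves $X$ unchanged outside $B_{s+t}$.

With $t=R-s$, (5.5) proves assertion 1, even for the pair $(X,\mathcal E)$. Applied to two copies of the same gas, it compares $\mathbb E[F(X)F'(X)]$ with $\mathbb E[F(X')F'(X)]$, which proves assertion 3.

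For assertion 2, let $F$ be a vector field supported in $B_1$ with $|F|\le1$, and put
$$Y=-\langle\mathcal E,F\rangle+\langle\nabla(G-G*\nu)*\sigma,F\rangle .$$
In both systems, $Y$ is the same function of $(X,\mathcal E)|_{B_2}$. By (4.5) and Lemma 4.2, its second moment is bounded. The total variation bound thus gives $|\mathbb EY-\mathbb E'Y|\le Ce^{-cR}$. By (4.5) again, $\mathbb EY=\mathbb E\langle\nabla G_{\mathbb T}\sigma,F\rangle$. This tends to $\sqrt\lambda\,\langle\nabla u,F\rangle$ as $\ell\to\infty$ and then $R_1\to\infty$. Taking the supremum over $F$ completes the proof. ∎

## 6. Proofs of Theorems 1–3

We first allow the two Laplacians to differ slightly. Let $W_t=W+t\phi$, $0\le t\le1$, be admissible, with $\phi\in\dot H^1$ bounded. Then $\partial_t\mathbb E_tF=-\operatorname{Cov}_t(F,X(\phi))$. By (2.3),
$$\|P_{N,W_1}-P_{N,W_0}\|_{TV}\le C\sqrt\lambda\,\|\nabla\phi\|_2,$$
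$$|\langle\partial_t\rho_t,f+h\rangle|\le C\lambda\|\nabla\phi\|_2\big(\|f\|_2+\|\nabla h\|_2\big).$$
Since $G=G_0+\nu*\nu*G\in L^2+\dot H^1$, the second bound implies
$$\operatorname{osc}(u_1-u_0)\le C\big(\|\phi\|_\infty+\|\nabla\phi\|_2\big),\qquad\|\nabla(u_1-u_0)\|_2\le C\|\nabla\phi\|_2.\tag{6.1}$$

**Corollary 6.1.** In Proposition 4.1, drop the assumption $\Delta W=\Delta W'$. Assume instead that both oscillations are at most $R/2$, and that
$$\epsilon_*:=R^{5/2}\|\Delta W-\Delta W'\|_{L^\infty(B_{2R})}\le1 .$$
Then assertions 1 and 2 hold with the additional errors $C\sqrt\lambda\,\epsilon_*$ and $C\epsilon_*$, respectively.

*Proof.* Take $\phi=G*\big(\mathbf 1_{B_{2R}}\Delta(W-W')\big)$. Then $\|\phi\|_\infty+\|\nabla\phi\|_2\le C\epsilon_*$, and $\Delta(W+\phi)=\Delta W'$ on $B_{2R}$. By (6.1), $(N,W+\phi)$ is $R$-regular. Apply Proposition 4.1 to $W+\phi$ and $W'$, and use the bounds above to return to $W$. ∎

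Now fix $\beta\le\beta_0(M)$ and $z\in\Sigma$. In Debye units, $\Delta W\le M^2$, and $\lambda=(4\pi\Gamma)^{-3/2}$ is large and independent of $N$. By (3.3) and Lemma 3.2, there is $r_0>0$ such that, for large $N$,
$$|\Delta W-1|\le\frac1{2\lambda},\qquad|u|\le1\qquad\text{on }B_{r_0T}.\tag{6.2}$$
This holds locally uniformly in $z$. In particular, the gas is $R$-regular whenever $C\log\lambda\le R\le r_0T/2$.

*Proof of Theorem 1.* First take $W=|x|^2/6$. By assertion 1 of Proposition 4.1, the laws of $X|_{B_s}$ form a Cauchy sequence in total variation for every $s$. They therefore define a limit process.

The limit is invariant under $O(3)$. It is also translation invariant, because Proposition 4.1 applies to $W$ and any fixed translate of $W$. Its intensity is $\lambda$. To see this, test the identity $\rho/\lambda=1-\Delta u$ against a cutoff on a large scale, and use $|u|\le1$; uniform integrability follows from (2.3). Let $\mathsf P_\Gamma$ be this process, rescaled to intensity one.

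For general $V$, apply Corollary 6.1 with $W'=|x|^2/6$ and let $N'\to\infty$. The total variation distance to the limit on $B_s$ is at most
$$Cs^3e^{-c(R-s)}+C\sqrt\lambda\,R^{5/2}\sup_{|x-z|\le2R/T}|\Delta V(x)-\Delta V(z)| .$$
Letting $N\to\infty$ and then $R\to\infty$ proves convergence. The two rates follow from the choices $R=C\log N$ and $R=cN^{1/3}$. ∎

*Proof of Theorem 2.* Apply assertion 3 of Proposition 4.1 with $R=r_0T/2$. The bound passes to $\mathsf P_\Gamma$ for local $F'$ by Theorem 1, and then to general $F'$ by martingale convergence. ∎

*Proof of Theorem 3.* Work in Debye units at $z$, and put $\Lambda=N^{1/3}\ell_N$, so that $\Lambda\to\infty$. In these units,
$$\lambda\|\nabla\varphi_N\|_2^2=\frac1{4\pi\beta}\int|\nabla\varphi|^2,\qquad|\nabla\varphi_N|\le C\Lambda^{-3/2},\qquad|\Delta\varphi_N|\le C\Lambda^{-5/2}.$$
Constants may now depend on $\beta$, $V$, $\varphi$, and a bounded range for the parameter $t$. Let $W_t=W-t\varphi_N$. By (3.2),
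$$\Delta(u_t-u_0)=-t\Delta\varphi_N-(\rho_t-\rho_0)/\lambda .$$
Therefore
$$\frac d{dt}\log\mathbb Ee^{t(X(\varphi_N)-\mathbb EX(\varphi_N))}=\int\varphi_N(\rho_t-\rho_0)=t\lambda\|\nabla\varphi_N\|_2^2+\lambda\int\nabla\varphi_N\cdot\nabla(u_t-u_0).\tag{6.3}$$

Around each point of $\operatorname{supp}\varphi_N$, apply Corollary 6.1 to $W_t$ and $W_0$, in the Debye units of that point, with $R=C\log\Lambda$. These units differ from those at $z$ by a bounded factor. The hypotheses hold for large $N$ by (6.1) and (6.2). It follows that, on each ball $B$ of a cover of the support by $O(\Lambda^3)$ balls of Debye size,
$$\int_B|\nabla(u_t-u_0)|\le C\Lambda^{-5/2}\log^{5/2}\Lambda .$$
The last term of (6.3) is thus $O(\Lambda^{-1}\log^{5/2}\Lambda)$. Integrating in $t$, the log-Laplace transform converges to $\frac{t^2}{8\pi\beta}\int|\nabla\varphi|^2$ for every real $t$. This proves the theorem. ∎
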